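\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\MT}{\mathcal{T}}
\newcommand{\MK}{\mathcal{K}}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\fid}{\mathrm{fid}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
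\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Whitham limit of isomonodromic deformations]{The asymptotics of isomonodromic deformations on compact Riemann surfaces: The Whitham limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study isomonodromic deformations of $\ep$-connections of arbitrary rank on compact Riemann surfaces of genus at least two, in the limit $\ep\to0$. Formal averaging arguments of Takasaki, Levin--Olshanetsky and Krichever predict a Hitchin flow on the Jacobian of a spectral curve which itself moves according to the Whitham equations. We prove this prediction for every initial condition, with error $O(\ep)$ in both the curve and the phase, as long as the curve stays smooth and simply branched. The proof passes through the Hitchin equations. We show that for large Higgs fields the isomonodromic foliation is exponentially close to the Gauss--Manin connection of the spectral curves. For short times, this also holds along Hitchin's subintegrable systems in the singular locus.
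\end{abstract}

\maketitle

\section{Introduction}

Isomonodromic deformations link the theory of special functions with the geometry of moduli spaces. They include the Painlev\'e equations, and over a family of compact Riemann surfaces they form the nonabelian Gauss--Manin connection. Their solutions are highly transcendental. However, the equations degenerate to an integrable system which is solved by theta functions, namely the Hitchin system. The problem of describing the former in terms of the latter goes back to Boutroux \cite{Bou} and Garnier \cite{Gar}.

Fix $n\geq2$ and $g\geq2$, and let $\MT$ be the Teichm\"uller space in genus $g$. An $\ep$-connection on a holomorphic bundle $E\to X$ is a $\CC$-linear map $\nabla:E\to E\otimes K_X$ with $\nabla(fs)=\ep\, s\otimes df+f\nabla s$. We write $\MM$ for the moduli space of stable $\ep$-connections of rank $n$ and degree zero, where both $X\in\MT$ and $\ep\in\CC$ vary, and we fix a Riemannian distance on $\MM$. The points with $\ep=0$ are Higgs bundles. For $\ep\neq0$, the operator $\ep^{-1}\nabla$ is a flat connection, and we can move $X$ while keeping its monodromy fixed. On time intervals of length $O(\ep)$, this motion tends to the flow of a quadratic Hitchin Hamiltonian \cite{LO,Chen}, which is linear on the Jacobian of a fixed spectral curve.

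In this paper, we describe the motion on time intervals which are independent of $\ep$. During such an interval the solution winds around the Jacobian about $1/\ep$ times, and the spectral curve changes by a definite amount.

Let $\MB\to\MT$ be the bundle of Hitchin bases, and let $\MB^\circ\subset\MB$ be the dense open set where the discriminant has only simple zeros. A point $b\in\MB^\circ$ determines a smooth spectral curve $\Sigma\to X$ with a set $R$ of simple ramification points, a tautological one-form $\lambda$, and periods $Z_c(b)=\oint_c\lambda$ for $c\in H_1(\Sigma,\mathbb Z)$. The Higgs bundles over $b$ are parametrized by the torus $\Theta_b$ of characters $\theta:H_1(\Sigma\setminus R,\mathbb Z)\to\mathrm U(1)$ which equal $-1$ on a small loop around each point of $R$. We denote them by $H(b,\theta)$. Along a path in $\MB^\circ$, we identify the homology groups, and hence the tori $\Theta_b$, by the Gauss--Manin connection.

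\subsection{The averaging problem for isomonodromic deformations}
Modulation equations for the spectral curve were derived by formal multiscale arguments by Takasaki \cite{Tak} for the Schlesinger system, and by Levin--Olshanetsky \cite{LO} and Krichever \cite{Kri} for curves of any genus. We take $\ep>0$ and use these Whitham equations in their real, or Boutroux, normalization:
\begin{equation}\label{eq:Whitham}
\frac{d}{ds}\Re Z_c(b(s))=0\quad\text{for all }c\in H_1(\Sigma,\mathbb Z).
\end{equation}
We call a solution of \eqref{eq:Whitham} a \emph{Whitham path}. For short times, a path in $\MT$ has a unique Whitham lift through any given point of $\MB^\circ$ (Lemma \ref{lem:Whitham}). The formal theory leaves the following question.

\begin{question}[cf.\ \cite{Tak,LO,Kri}]\label{q:main}
As $\ep\to0$, is an isomonodromic family of $\ep$-connections approximated, on time intervals independent of $\ep$, by a modulated Hitchin flow whose spectral curve solves the Whitham equations?
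\end{question}

For Painlev\'e equations, asymptotics of this type have been established by Riemann--Hilbert methods, see \cite{Kit,FIKN}. The spectral curves are then elliptic and the Stokes graphs are finite. On a compact surface the Stokes lines are typically dense, and we know of no rigorous treatment. The general theory of averaging does not settle the question either. With several frequencies, resonances force one to discard an exceptional set of initial conditions, and the phase is not controlled \cite[Chapter 6]{AKN}. We show that the answer on compact Riemann surfaces is affirmative, with no exceptional set.

\begin{theorem}\label{thm:main}
Let $b(s)$, $0\leq s\leq1$, be a Whitham path in $\MB^\circ$ over a path $X_s$ in $\MT$. There are constants $\eta,\ep_0,C>0$ with the following property. Let $0<\ep<\ep_0$, let $m_0$ be an $\ep$-connection on $X_0$ at distance less than $\eta$ from the Hitchin fiber over $b(0)$, and let $m_s$ be its isomonodromic deformation to $X_s$. Then there are a Whitham path $b_\ep(s)$ over $X_s$ and a character $\vartheta_0\in\Theta_{b_\ep(0)}$ such that
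\[
\dist\big(m_s,\,H(b_\ep(s),\vartheta_s)\big)\leq C\ep\qquad\text{for all }0\leq s\leq1,
\]
where
\begin{equation}\label{eq:phase}
\vartheta_s(c)=\vartheta_0(c)\exp\Big(\frac{Z_c(b_\ep(s))-Z_c(b_\ep(0))}{\ep}\Big).
\end{equation}
\end{theorem}

The exponent in \eqref{eq:phase} is purely imaginary by \eqref{eq:Whitham}. If $m_0$ converges to a Higgs bundle over $b(0)$ as $\ep\to0$, then $b_\ep(0)\to b(0)$, so every limit point of $m_s$ has spectral curve $b(s)$. The path $b_\ep$ has to depend on $\ep$, because a change of order $\ep$ in the curve changes the phase by order one. The case of complex $\ep$ reduces to $\ep>0$ after multiplying the $\ep$-connection by a unit scalar.

\subsection{Isomonodromic deformations of large Higgs fields}
We deduce Theorem \ref{thm:main} from a sharper statement about the nonabelian Hodge correspondence. For $t>0$, let $\rho_t(b,\theta)$ be the representation which corresponds to $H(b,\theta)$ with its Higgs field multiplied by $t$. Conversely, for an irreducible representation $\rho$ and $X\in\MT$, let $\sH_t(\rho,X)$ be the corresponding Higgs bundle on $X$ with its Higgs field divided by $t$. The maps $X\mapsto\sH_1(\rho,X)$ are the isomonodromic leaves studied in \cite{CTW,Hit26}.

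\begin{theorem}\label{thm:harmonic}
Let $b(s)$, $0\leq s\leq1$, be a Whitham path in $\MB^\circ$ over $X_s$. There are $C,\delta,t_0>0$ such that, for all $t\geq t_0$, $\theta\in\Theta_{b(0)}$ and $0\leq s\leq1$,
\begin{equation}\label{eq:harmonic}
\dist\Big(\sH_t\big(\rho_t(b(0),\theta),X_s\big),\,H(b(s),\theta)\Big)\leq Ce^{-\delta t}.
\end{equation}
The same constants serve for all Whitham paths over $X_s$ which start near $b(0)$.
\end{theorem}

In other words, the real periods and the holonomy $\theta$ are adiabatic invariants with exponential accuracy. This is what one expects from the picture of Gaiotto, Moore and Neitzke \cite{GMN}. In rank two, Whitham paths preserve a measured foliation \cite{HM}, and the motion of the spectral curve at leading order is implicit in the work of Wolf \cite{Wolf} and Daskalopoulos--Dostoglou--Wentworth \cite{DDW}. Ott--Swoboda--Wentworth--Wolf \cite{OSWW} relate $\theta$ to a bending cocycle. For the local behavior of harmonic maps of high energy in higher rank, see Sagman--Smillie \cite{SS}.

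The method also applies to certain singular spectral curves, which we call admissible (Definition \ref{def:admissible}). Here $\Sigma$ denotes the normalization, and $H(b,\theta)$ is the pushforward of a line bundle on it. In rank two, this includes the subintegrable systems of Hitchin \cite{Hit19} with irreducible spectral curve.

\begin{theorem}\label{thm:singular}
Let $b(s)$, $0\leq s\leq1$, be a smooth path of admissible spectral data which satisfies \eqref{eq:Whitham}. Then there are $s_0,C,\delta,t_0>0$ such that \eqref{eq:harmonic} holds for all $t\geq t_0$, $\theta\in\Theta_{b(0)}$ and $0\leq s\leq s_0$.
\end{theorem}

Our starting point is the method by which He, Horn and Li \cite{HHL} compare the Hitchin metric with the semi-flat metric. It builds on work of Mazzeo--Swoboda--Weiss--Witt \cite{MSWW}, Fredrickson \cite{Fre}, Mochizuki--Szab\'o \cite{MS} and Mochizuki \cite{Moc}. One glues fiducial solutions to a flat line bundle on the normalized spectral curve, which is exponentially accurate. One then deforms the spectral curve while keeping fixed both the holonomy of the line bundle and the structure near the branch points. In \cite{HHL} the surface $X$ is fixed, and here we move it as well.

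The new observation is that, along a Whitham path, the resulting approximate connections are \emph{exactly} gauge equivalent. The gauge transformation is exponentially large, so an approximation to all orders in $\ep$ would not survive it. An exponentially accurate one survives for a short time, after which the harmonic metric restores the accuracy and the argument can be repeated.

We do not treat connections with poles, and in particular not the Schlesinger system itself. Theorems \ref{thm:main} and \ref{thm:harmonic} also say nothing about a Whitham path once it leaves $\MB^\circ$.

\section{Connections, Higgs bundles and spectral data}
This section collects the standard facts that we need and fixes the local frames in which all estimates are made.

\subsection{The moduli space of $\ep$-connections}
After choosing a reference $(1,0)$-connection $\pa_0$ on a smooth bundle, we write an $\ep$-connection as a pair $(\dbar,\ep\pa_0+\alpha)$, with $\alpha$ an endomorphism-valued $(1,0)$-form. We use the following three facts.

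\begin{enumerate}
\item[(M1)] The space $\MM$ is a complex manifold, and $\MM\to\MT\times\CC$ is a submersion. For $\ep\neq0$, stability means irreducibility. See \cite{Sim94,Sim97}.

\item[(M2)] Near a stable point, the quotient map from pairs of Sobolev class $H^2$ to $\MM$ is smooth, by the Kuranishi slice construction (see \cite{CW,CTW}). Hence for a compact smooth family of stable Higgs bundles $(X,\dbar_E,\vp)$ there are $d_*,C>0$ as follows. If $(\dbar,\ep\pa_0+\alpha)$ is an $\ep$-connection on the same surface $X$ and
\[
d:=|\ep|+\|\dbar-\dbar_E\|_{H^2}+\|\alpha-\vp\|_{H^2}<d_*,
\]
then it is stable, and its distance from $(\dbar_E,\vp)$ in $\MM$ is at most $Cd$.

\item[(M3)] Given a Hermitian metric $h$, write a connection as $\nabla=D+\Psi$ with $D$ unitary and $\Psi$ Hermitian. If $\nabla$ is flat, then $h$ is called harmonic when $D^*\Psi=0$. In this case $(D^{0,1},\Psi^{1,0})$ is a Higgs bundle and $h$ solves its Hitchin equation $F_D+\Psi\wedge\Psi=0$. This defines a homeomorphism between the moduli spaces of irreducible flat connections and of stable Higgs bundles of degree zero \cite{Hit87a,Don,Cor,Sim88,Sim94}.
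\end{enumerate}

Let $\nabla=D+\Psi$ be a flat connection on $X$ with irreducible monodromy $\rho$, decomposed with respect to a harmonic metric. We obtain two points of $\MM$,
\[
\sH_t(\rho,X)=(D^{0,1},t^{-1}\Psi^{1,0}),\qquad \sC_\ep(\rho,X)=(\nabla^{0,1},\ep\nabla^{1,0}).
\]
The isomonodromic deformations of $\ep$-connections are the maps $X\mapsto\sC_\ep(\rho,X)$.

\subsection{Spectral data}
A \emph{spectral datum} $b$ consists of a surface $X\in\MT$, a holomorphic map $\pi:\Sigma\to X$ of degree $n$ from a connected compact Riemann surface, and a section $\lambda\in H^0(\Sigma,\pi^*K_X)$. We also regard $\lambda$ as a holomorphic one-form on $\Sigma$. Away from the branch values it gives $n$ local one-forms $\lambda_1,\dots,\lambda_n$ on $X$, and the discriminant is $\prod_{i<j}(\lambda_i-\lambda_j)^2$.

\begin{definition}\label{def:admissible}
A spectral datum is \emph{admissible} if its discriminant is not identically zero and has a simple zero at every branch value of $\pi$.
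\end{definition}

The points of $\MB^\circ$ are the admissible data whose discriminant has no other zeros. A family of spectral data is called smooth if $X$, $\Sigma$, $\pi$ and $\lambda$ vary smoothly.

Let $b$ be admissible and let $p$ be a branch value. There is exactly one ramification point over $p$, and it is simple. The two sheets through it can be written as
\begin{equation}\label{eq:local}
\lambda=\mu+w\,dz,\qquad w^2=z.
\end{equation}
Here $\mu$ is a holomorphic one-form near $p$, the function $w$ is a coordinate on $\Sigma$, and $z$ is a coordinate centered at $p$ which is unique up to a cube root of unity.

A character $\theta\in\Theta_b$ is the holonomy of a flat unitary line bundle $(\ML,D_\infty)$ on $\Sigma\setminus R$. Near a ramification point, choose a two-valued parallel unit section $v$. Then $w^{-1/2}v$ is single-valued, and we extend $\ML$ to a holomorphic line bundle $L$ on $\Sigma$ by declaring this section to be a generator. We set
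\[
H(b,\theta)=(E,\vp)=(\pi_*L,\pi_*\lambda).
\]
The metric of $\ML$ induces a flat metric $h_\infty$ on $E$ away from the branch values, the limiting configuration. We denote its Chern connection by $D_\infty$ as well.

Near $p$ we have $E=V\oplus\mathcal Ov_3\oplus\dots\oplus\mathcal Ov_n$. The $v_j$ are parallel unit sections on the unramified sheets, and $V$ has the frame $e_1=w^{-1/2}v$, $e_2=w^{1/2}v$. In this frame,
\begin{equation}\label{eq:frame}
\vp|_V=\mu+\vp_0,\qquad \vp_0=\begin{pmatrix}0&z\\1&0\end{pmatrix}dz,\qquad h_\infty|_V=2\diag\big(|z|^{-1/2},|z|^{1/2}\big).
\end{equation}
We call $(e_1,e_2,v_3,\dots,v_n)$ a \emph{standard frame}. Away from the branch values, a standard frame is one formed by parallel unit sections of $\ML$.

By \eqref{eq:frame}, $\det h_\infty$ is a smooth flat metric, so $\deg E=0$. The characteristic polynomial of $\vp$ is irreducible, so $H(b,\theta)$ is stable. For fixed $b$, the map $\theta\mapsto L$ is equivariant under $\operatorname{Hom}(H_1(\Sigma,\mathbb Z),\mathrm U(1))\cong\operatorname{Jac}(\Sigma)$. Together with the spectral correspondence \cite{Hit87b,BNR}, this shows that $(b,\theta)\mapsto H(b,\theta)$, for $b\in\MB^\circ$, is a diffeomorphism onto an open subset $\MM^\circ$ of $\{\ep=0\}\subset\MM$.

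\subsection{The Whitham connection}
\begin{lemma}\label{lem:Whitham}
Let $b\in\MB^\circ$ lie over $X$. For every $X'$ near $X$, there is a unique point $\mathcal W(b,X')\in\MB^\circ$ near $b$ and over $X'$ which has the same real periods as $b$. It depends smoothly on $(b,X')$.
\end{lemma}

\begin{proof}
For fixed $X$, the derivative of $b\mapsto[\lambda]\in H^1(\Sigma,\CC)$ is the standard isomorphism from the Hitchin base onto $H^0(\Sigma,K_\Sigma)$, see \cite{Hit87b,BNR}. Taking real parts maps this space isomorphically onto $H^1(\Sigma,\RR)$. The lemma follows from the implicit function theorem.
\end{proof}

\section{Exponential accuracy of the approximate connection}
Throughout this section and the next two, $\MK$ is a compact set of parameters in a smooth family of admissible spectral data. We equip the surfaces $X$ with a smooth family of conformal metrics. Norms are computed in standard frames, whose transition functions are bounded with all derivatives, uniformly in $b\in\MK$ and $\theta\in\Theta_b$. Constants may depend on $\MK$, but not on $b$, $\theta$ or $t$. A quantity is \emph{polynomially bounded} if each of its $C^m$ norms is bounded by a power of $t$ for large $t$.

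The construction below follows \cite{MSWW,Fre,HHL}. We give the proofs because we need uniformity in $X$, and because we need a converse in which the flat connection is prescribed.

\subsection{The fiducial solution}
Let $\psi$ be the solution of $\psi''+x^{-1}\psi'=\frac12\sinh2\psi$ on $(0,\infty)$ which behaves like $-\frac13\log x$ at $0$ and decays at infinity. The decay is exponential, with all derivatives. Put $u_t=\psi(\frac83t|z|^{3/2})$. By \cite[Section 3]{MSWW}, the metric
\[
h_t^\fid=2\diag\big(|z|^{-1/2}e^{-u_t},\,|z|^{1/2}e^{u_t}\big)
\]
is smooth on $\CC$ and solves the Hitchin equation for $(V,t\vp_0)$. We denote the resulting flat connection by $\nabla_t^\fid$. The substitution
\begin{equation}\label{eq:scaling}
\tilde z=t^{2/3}z,\qquad \tilde e_1=t^{-1/6}e_1,\qquad\tilde e_2=t^{1/6}e_2
\end{equation}
carries $(t\vp_0,h_t^\fid,h_\infty)$ to $(\vp_0,h_1^\fid,h_\infty)$. In particular, $h_t^\fid$ and its inverse are polynomially bounded on compact sets.

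\subsection{The approximate connection}
Choose $r>0$ such that, for all $b\in\MK$, the coordinate discs $\{|z|\leq2r\}$ around the branch values are defined, are disjoint, and contain no further zero of the discriminant. Let $U_p=\{|z|\leq r\}$. Fix a cut-off function $\chi(|z|)$ which equals $1$ for $|z|\leq r/2$ and $0$ for $|z|\geq3r/4$.

Define $h_t^\app$ by replacing $h_\infty|_V$ on each $U_p$ with
\[
2\diag\big(|z|^{-1/2}e^{-\chi u_t},\,|z|^{1/2}e^{\chi u_t}\big).
\]
Let $D$ be the Chern connection of $h_t^\app$, let $\Psi=t(\vp+\vp^\dagger)$, and set
\[
\nabla^\app=\nabla^\app_t(b,\theta)=D+\Psi.
\]
All of these objects are polynomially bounded. Outside the discs,
\begin{equation}\label{eq:outside}
\nabla^\app=\pi_*\big(D_\infty+2t\Re\lambda\big).
\end{equation}
On $U_p$, in a standard frame,
\begin{equation}\label{eq:inside}
\nabla^\app=\big(\nabla_t^V+2t\Re\mu\big)\oplus\bigoplus_{j\geq3}\big(d+2t\Re\lambda_j\big).
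\end{equation}
The connection $\nabla_t^V$ depends only on $t$ and $\chi$, and not on $(b,\theta)$. It agrees with $\nabla_t^\fid$ for $|z|\leq r/2$, and differs from it on $U_p$ by $O(e^{-\delta_1t})$ in every $C^m$ norm, for some $\delta_1>0$. After decreasing $\delta_1$, we therefore have
\begin{equation}\label{eq:error}
\|F_D+\Psi\wedge\Psi\|_{H^1}\leq Ce^{-\delta_1t},\qquad \Tr(F_D+\Psi\wedge\Psi)=0,\qquad D^*\Psi=0.
\end{equation}
The second identity holds because $\det h_t^\app=\det h_\infty$, and the third because $\vp$ is holomorphic.

\subsection{The linearized operator}
Let $\mathcal H^k$ be the space of $H^k$ sections of $\End E$ which are traceless and Hermitian with respect to $h_t^\app$. Consider
\[
L_t\gamma=D^*D\gamma+\sum_{k=1}^2[\Psi_k,[\Psi_k,\gamma]],
\]
where $\Psi_1,\Psi_2$ are the components of $\Psi$ in an orthonormal coframe.

\begin{lemma}\label{lem:gap}
The operator $L_t:\mathcal H^3\to\mathcal H^1$ is invertible, and the norm of its inverse is bounded by a power of $t$.
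\end{lemma}

\begin{proof}
We first show that, for $t\geq1$ and with $L^2$ norms taken with respect to $h_t^\app$,
\begin{equation}\label{eq:gap}
\|\gamma\|^2\leq C\big(\|D\gamma\|^2+\|[\Psi,\gamma]\|^2\big)=C\langle L_t\gamma,\gamma\rangle.
\end{equation}
Let $X^\circ$ be the complement of the discs $U_p$ and of small disjoint discs around the remaining zeros of the discriminant. These can be chosen uniformly for $b$ near a given point of $\MK$, which suffices by compactness.

On $X^\circ$, write $\gamma=\gamma_0+\gamma_\perp$, where $\gamma_0$ is diagonal with respect to the eigenlines of $\vp$ and $\gamma_\perp$ is off-diagonal. This splitting is orthogonal and parallel. The eigenvalues of $\vp$ are uniformly separated on $X^\circ$, so $|\gamma_\perp|\leq C|[\Psi,\gamma]|$. The diagonal part is a real function on the connected surface $\pi^{-1}(X^\circ)$. Its mean vanishes since $\Tr\gamma=0$, and its differential is controlled by $D\gamma$. By the Poincar\'e inequality, $\|\gamma\|^2_{L^2(X^\circ)}$ is bounded by the right-hand side of \eqref{eq:gap}.

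Every function $u\in H^1(X)$ satisfies $\|u\|_{L^2(X)}\leq C(\|u\|_{L^2(X^\circ)}+\|du\|_{L^2(X)})$. We apply this to $u=|\gamma|$ and use Kato's inequality $|du|\leq|D\gamma|$. This proves \eqref{eq:gap}.

Thus $L_t$ is a self-adjoint elliptic operator whose inverse is uniformly bounded on $L^2$. In standard frames, it is the scalar Laplacian plus lower order terms with polynomially bounded coefficients. Elliptic estimates and interpolation give the stated bound.
\end{proof}

\subsection{Exact solutions near the approximate connection}
\begin{proposition}\label{prop:exact}
There is $\delta_0>0$ such that the following statements hold for all $b\in\MK$ and $\theta\in\Theta_b$.
\begin{enumerate}
\item[(i)] For large $t$, there is a traceless one-form $a$ with $\|a\|_{H^2}\leq e^{-\delta_0t}$ such that $\nabla^\app+a$ is flat and has monodromy $\rho_t(b,\theta)$.
\item[(ii)] Let $0<\delta'<\delta\leq\delta_0$, and let $t$ be large in terms of $\delta$ and $\delta'$. If $a$ is a smooth traceless one-form with $\|a\|_{H^2}\leq e^{-\delta t}$ and $\nabla^\app+a$ is flat, then its monodromy $\rho$ is irreducible and
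\[
\dist\big(\sH_t(\rho,X),H(b,\theta)\big)\leq e^{-\delta't}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Both parts use the same contraction argument. Suppose that $N:\mathcal H^3\to\mathcal H^1$ is smooth, that for some $M$ and $\delta>0$
\begin{equation}\label{eq:Newton}
\|N(0)\|+\|dN_0-L_t\|\leq t^Me^{-\delta t},
\end{equation}
and that $\|d^2N\|\leq t^M$ on the unit ball. Let $0<\delta''<\delta$. By Lemma \ref{lem:gap}, for large $t$ the map $\gamma\mapsto\gamma-L_t^{-1}N(\gamma)$ is a contraction of the ball of radius $e^{-\delta''t}$. Hence $N$ has a zero in this ball. For the two maps $N$ below, the bound on $d^2N$ holds because $H^2$ and $H^3$ are algebras and all coefficients are polynomially bounded in these norms. Their zeros are smooth by elliptic regularity.

(i) Consider the Higgs bundle $(e^\gamma\circ\dbar_E\circ e^{-\gamma},\,te^\gamma\vp e^{-\gamma})$ with the fixed metric $h_t^\app$. Let $D_\gamma+\Psi_\gamma$ be the associated connection, and put
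\[
N(\gamma)=i*(F_{D_\gamma}+\Psi_\gamma\wedge\Psi_\gamma).
\]
This is Hermitian and traceless. At $\gamma=0$, the variations of $D_\gamma$ and $\Psi_\gamma$ are $D^{1,0}\gamma-D^{0,1}\gamma$ and $t[\gamma,\vp-\vp^\dagger]$, which gives $dN_0=L_t$. So \eqref{eq:Newton} holds with $\delta=\delta_1$ by \eqref{eq:error}. At the zero of $N$, the connection $D_\gamma+\Psi_\gamma$ is flat with monodromy $\rho_t(b,\theta)$. Its difference from $\nabla^\app$ is traceless, and is bounded in $H^2$ by a power of $t$ times $\|\gamma\|_{H^3}$. This proves (i) with $\delta_0=\delta_1/2$.

(ii) Now decompose $e^\gamma\circ(\nabla^\app+a)\circ e^{-\gamma}=D_\gamma+\Psi_\gamma$ with respect to $h_t^\app$, and put
\[
N(\gamma)=-D_\gamma^*\Psi_\gamma.
\]
This is Hermitian, and it is traceless because $\Tr\Psi_\gamma=2t\Re\Tr\vp$ is a harmonic form. If $a=0$, then $N(0)=0$ by \eqref{eq:error}. In that case the variations of $D_\gamma$ and $\Psi_\gamma$ are $-[\Psi,\gamma]$ and $-D\gamma$, which again gives $dN_0=L_t$. Hence \eqref{eq:Newton} holds for the given $a$.

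Choose $\delta'<\delta''<\delta$. At the zero of $N$, the metric $h_t^\app$ is harmonic for the flat connection $D_\gamma+\Psi_\gamma$. The pair $(D_\gamma^{0,1},t^{-1}\Psi_\gamma^{1,0})$ is a Higgs bundle, and its $H^2$ distance from $(\dbar_E,\vp)$ is at most a power of $t$ times $e^{-\delta''t}$. The claim follows from (M2) and (M3).
\end{proof}

\section{Gauss--Manin deformations}
In this section we compare the approximate connections over two different Riemann surfaces and prove Theorems \ref{thm:harmonic} and \ref{thm:singular}. As in the description of Gauss--Manin families in \cite{Moc} and \cite[Section 5]{HHL}, we use identifications which are rigid near the branch values.

\subsection{Transport of the approximate connection}
Primes denote the objects attached to a second datum $b'$.

\begin{lemma}\label{lem:diffeo}
If $b,b'\in\MK$ are sufficiently close, there are diffeomorphisms $F:X\to X'$ and $\widetilde F:\Sigma\to\Sigma'$ with $\pi'\circ\widetilde F=F\circ\pi$ and the following properties.
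\begin{enumerate}
\item[(i)] $F$ is compatible with the markings, and $\widetilde F$ induces the Gauss--Manin identification on homology.
\item[(ii)] Over each $U_p$, the maps $F$ and $\widetilde F$ are the identity in the coordinates $z$ and $w$ of \eqref{eq:local}.
\item[(iii)] $F$ and $F^{-1}$ are uniformly bounded in every $C^m$, and $\|\widetilde F^*\lambda'-\lambda\|_{C^m}\leq C_m\dist(b,b')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $b_0\in\MK$. For $b$ near $b_0$, the branch values and the coordinates $z$ and $w$ can be chosen to depend smoothly on $b$. By isotopy extension, there is a smooth family of diffeomorphisms $F_b:X_{b_0}\to X_b$, with $F_{b_0}=\mathrm{id}$, which equal the identity in the coordinates $z$ on the discs. These maps preserve the branch values, so they lift to the covers by the homotopy lifting property. By continuity, the lifts are the identity in the coordinates $w$. Take $F=F_{b'}\circ F_b^{-1}$, and cover $\MK$ by finitely many such neighborhoods.
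\end{proof}

The next proposition is where the Whitham equations enter.

\begin{proposition}\label{prop:transport}
Let $b,b'\in\MK$ be sufficiently close, and suppose that they have the same real periods. Let $\theta\in\Theta_b=\Theta_{b'}$. Then there is an isomorphism of smooth bundles $\Gamma:F^*E'\to E$ such that
\[
\Gamma^{-1}\circ\nabla_t^\app(b,\theta)\circ\Gamma=F^*\nabla_t^\app(b',\theta).
\]
Moreover, every $\End E$-valued one-form $a$ satisfies, for $t\geq1$,
\[
\|F_*(\Gamma^{-1}a\Gamma)\|_{H^2}\leq Ct^2e^{Ct\dist(b,b')}\|a\|_{H^2}.
\]
\end{proposition}

\begin{proof}
The flat unitary bundles $\widetilde F^*\ML'$ and $\ML$ have the same holonomy, so we may identify them. This identifies $F^*E'$ with $E$ away from the branch values. By Lemma \ref{lem:diffeo}(ii), the identification sends standard frames to standard frames on each $U_p$, and so it extends over $X$.

Since the real periods agree, there is a smooth real function $\xi$ on $\Sigma$, of mean zero, such that
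\[
d\xi=2\Re(\widetilde F^*\lambda'-\lambda).
\]
By Lemma \ref{lem:diffeo}(iii), $\|\xi\|_{C^2}\leq C\dist(b,b')$.

On the ramified component of $\pi^{-1}(U_p)$, the terms $w\,dz$ in \eqref{eq:local} cancel, and $d\xi=2\Re(F^*\mu'-\mu)$ is pulled back from $U_p$. This component is connected, so $\xi$ itself is pulled back from a smooth function on $U_p$. Therefore multiplication by $\xi$ defines a smooth endomorphism $\Xi$ of $E$ over all of $X$. On $U_p$, it acts by a scalar function on $V$ and on each of the remaining summands.

The connection $\nabla_t^V$ in \eqref{eq:inside} is the same for $b$ and $b'$. Hence \eqref{eq:outside} and \eqref{eq:inside} give
\[
F^*\nabla_t^\app(b',\theta)=\nabla_t^\app(b,\theta)+t\,\pi_*(d\xi)=e^{-t\Xi}\circ\nabla_t^\app(b,\theta)\circ e^{t\Xi}.
\]
We take $\Gamma=e^{t\Xi}$. In standard frames, conjugation by $\Gamma$ multiplies each matrix entry by $e^{t(\xi_j-\xi_i)}$, where $\xi_i,\xi_j$ are values of $\xi$ on two sheets. This gives the estimate.
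\end{proof}

\subsection{Short deformations}
\begin{proposition}\label{prop:step}
There are $d_0,\delta,t_0>0$ with the following property. If $b,b'\in\MK$ have the same real periods and $\dist(b,b')\leq d_0$, then for all $t\geq t_0$ and all $\theta$,
\[
\dist\Big(\sH_t\big(\rho_t(b,\theta),X'\big),\,H(b',\theta)\Big)\leq e^{-\delta t}.
\]
\end{proposition}

\begin{proof}
Let $a$ be given by Proposition \ref{prop:exact}(i), and put $a'=F_*(\Gamma^{-1}a\Gamma)$. By Proposition \ref{prop:transport}, the connection $\nabla_t^\app(b',\theta)+a'$ on $X'$ is flat and has monodromy $\rho_t(b,\theta)$. The form $a'$ is traceless, and
\[
\|a'\|_{H^2}\leq Ct^2e^{(Cd_0-\delta_0)t}.
\]
Choose $d_0$ with $Cd_0\leq\delta_0/4$. Then $\|a'\|_{H^2}\leq e^{-\delta_0t/2}$ for large $t$, and Proposition \ref{prop:exact}(ii) gives the result with $\delta=\delta_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
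Apply Proposition \ref{prop:step} to the family $b(s)$, $0\leq s\leq1$, with $b=b(0)$ and $b'=b(s)$ for small $s$.
\end{proof}

\subsection{Long deformations}
On $\MB^\circ$ the argument can be iterated, because $\MM^\circ$ is open in the moduli space of Higgs bundles.

\begin{proof}[Proof of Theorem \ref{thm:harmonic}]
Let $\MK_1\subset\MK\subset\MB^\circ$ be compact neighborhoods of the path, with $\MK_1$ in the interior of $\MK$. By Lemma \ref{lem:Whitham}, there is $d_1>0$ such that the following holds whenever $b\in\MK_1$ and $X'$ is within $d_1$ of the surface underlying $b$: the point $\mathcal W(b,X')$ is defined, lies in $\MK$, and is within $d_0$ of $b$. The maps
\[
H(b,\theta)\longmapsto H(\mathcal W(b,X'),\theta)
\]
are smooth, so at small distances they have a common Lipschitz constant $\Lambda\geq1$.

Given $s$, choose $0=s_0\leq s_1\leq\dots\leq s_N=s$, with $N$ independent of $s$ and $t$, such that consecutive surfaces are within $d_1$ and $b(s_{j+1})=\mathcal W(b(s_j),X_{s_{j+1}})$. Let $\rho=\rho_t(b(0),\theta)$ and
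\[
E_j=\dist\big(\sH_t(\rho,X_{s_j}),H(b(s_j),\theta)\big),
\]
so that $E_0=0$.

If $E_j$ is small, then $\sH_t(\rho,X_{s_j})=H(\tilde b,\tilde\theta)$ for some $\tilde b\in\MK_1$ and $\tilde\theta\in\Theta_{\tilde b}$. This means that $\rho=\rho_t(\tilde b,\tilde\theta)$. By Proposition \ref{prop:step}, the Higgs bundle $\sH_t(\rho,X_{s_{j+1}})$ is within $e^{-\delta t}$ of $H(\mathcal W(\tilde b,X_{s_{j+1}}),\tilde\theta)$. Hence
\[
E_{j+1}\leq\Lambda E_j+e^{-\delta t}.
\]
For large $t$, induction gives $E_N\leq N\Lambda^Ne^{-\delta t}$.

By Lemma \ref{lem:Whitham}, Whitham paths over $X_s$ which start near $b(0)$ exist for $0\leq s\leq1$ and stay near $b(s)$. The same constants therefore apply to them.
\end{proof}

\section{Comparison with $\ep$-connections}
It remains to locate in $\MM$ the $\ep$-connection of a large Higgs bundle. From now on we set
\[
t=\frac1{2\ep}.
\]
Away from the branch values this is a unitary change of gauge. Near them, we compare the fiducial connection with the Airy equation by matching their decaying solutions. This is the familiar device of matching Stokes data, as used for local parametrices in \cite{FIKN}.

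\subsection{The fiducial connection and the Airy equation}
On the bundle $V$ over $\CC$, let $\nabla^\Ai=d+2\vp_0$ in the frame $(e_1,e_2)$. Put $W=\frac23w^3$, so that $dW=w\,dz$. Let $U$ be the $h_\infty$-unitary automorphism of $V$ over $\CC^*$ which acts by $e^{2i\Im W}$ on the eigenline of $\vp_0$ with eigenvalue $w\,dz$.

\begin{lemma}\label{lem:Airy}
There is a smooth automorphism $G$ of $V$ over $\CC$ such that $\det G=1$, $G^{-1}\circ\nabla_1^\fid\circ G=\nabla^\Ai$, and
\[
\big|D_\infty^m(U^{-1}G-1)\big|_{h_\infty}\leq C_m|z|^{-3/2-m}\qquad\text{for }|z|\geq1,\ m\geq0.
\]
\end{lemma}

\begin{proof}
For $k\in\mathbb Z/3$, let $\phi_k=2\pi k/3$. On the sector $|\arg z-\phi_k|<\pi$, choose the branch of $w$ for which $W=W_k$ is positive on the ray $\arg z=\phi_k$. Let
\[
v_k=\frac{we_1+e_2}{2w^{1/2}}
\]
be a corresponding parallel unit eigenvector. Fix a small $\kappa>0$, and let $S_k$ be the sector $|\arg z-\phi_k|\leq2\pi/3+\kappa$. On the component $S_{k,k+1}$ of $S_k\cap S_{k+1}$ which contains the rays $\phi_k$ and $\phi_{k+1}$, we have $W_{k+1}=-W_k$. There $(v_k,v_{k+1})$ is a unitary frame, and $v_k\wedge v_{k+1}$ is a nonzero constant multiple of $e_1\wedge e_2$.

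\emph{Airy solutions.} The section $-\frac12y'e_1+ye_2$ is $\nabla^\Ai$-flat if and only if $y''=4zy$. Take $y$ to be a multiple of $\Ai(4^{1/3}e^{-i\phi_k}z)$. The asymptotics of $\Ai$ and $\Ai'$ \cite[Chapter 11]{Olv} give a flat section with
\begin{equation}\label{eq:Airysol}
\sigma_k^\Ai=e^{-2W_k}\big(v_k+O(|z|^{-3/2})\big)\qquad\text{on }S_k.
\end{equation}

\emph{Fiducial solutions.} We claim that, if $\kappa$ is small, there are $c>0$ and a $\nabla_1^\fid$-flat section with
\begin{equation}\label{eq:fidsol}
\sigma_k^\fid=e^{-2\Re W_k}\big(v_k+O(e^{-c|z|^{3/2}})\big)\qquad\text{on }S_k.
\end{equation}
Indeed, by the decay of $\psi$, we have $\nabla_1^\fid=D_\infty+\vp_0+\vp_0^{\dagger_{h_\infty}}+A$, where $A$ and all its derivatives are $O(e^{-c_1|z|^{3/2}})$ for some $c_1>0$. Write $\sigma=e^{-2\Re W_k}y$ in a parallel unitary eigenframe whose first vector is $v_k$. The flatness equation becomes
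\begin{equation}\label{eq:ODE}
dy=\diag(0,\,4\,d\Re W_k)\,y-Ay.
\end{equation}
When $A$ is omitted, the propagator of \eqref{eq:ODE} has norm at most one along any path on which $\Re W_k$ does not increase. A point with $|\arg z-\phi_k|\leq2\pi/3$ is reached by such a path: come in from infinity along the ray $\phi_k$, then follow a circular arc. Solving the Volterra equation on the ray and applying Gronwall's inequality on the arc, we obtain a solution with $y-v_k=O(|z|e^{-c_1|z|^{3/2}})$.

Continuing along the arc by a further angle $\kappa$ multiplies this error by at most $C\exp\big(\frac83(1-\cos\frac{3\kappa}2)|z|^{3/2}\big)$. For small $\kappa$, this proves \eqref{eq:fidsol}. By \eqref{eq:ODE}, the derivatives of $y-v_k$ are exponentially small as well.

\emph{Matching.} Both connections preserve $e_1\wedge e_2$, so the Wronskian of two flat sections is constant. Letting $z\to\infty$ in $S_{k,k+1}$, we find
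\[
\sigma_k^\Ai\wedge\sigma_{k+1}^\Ai=v_k\wedge v_{k+1}=\sigma_k^\fid\wedge\sigma_{k+1}^\fid\qquad\text{for all }k\in\mathbb Z/3.
\]
Define $G$ by $G\sigma_k^\Ai=\sigma_k^\fid$ for $k=0,1$. Then $G$ is smooth on $\CC$, intertwines the two connections, and has determinant one. A flat section is determined by its Wronskians with $\sigma_0$ and $\sigma_1$, so $G\sigma_2^\Ai=\sigma_2^\fid$ as well.

On $S_{k,k+1}$, define $P$ and $Q$ by
\[
P(e^{-2\Re W_j}v_j)=\sigma_j^\fid,\qquad Q(e^{-2W_j}v_j)=\sigma_j^\Ai,\qquad j=k,k+1.
\]
Then $GQ=PU$, that is, $U^{-1}G=(U^{-1}PU)Q^{-1}$. By \eqref{eq:fidsol}, the endomorphism $U^{-1}PU-1$ is exponentially small with all derivatives. By \eqref{eq:Airysol}, $Q-1=O(|z|^{-3/2})$. Since $Q$ is holomorphic, the Cauchy estimates give the required bounds for its derivatives on the closed sector between $\phi_k$ and $\phi_{k+1}$. These three sectors cover $\CC^*$.
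\end{proof}

Let $G_t$ and $U_t$ be obtained from $G$ and $U$ by the substitution \eqref{eq:scaling}. Then $U_t$ acts by $e^{2it\Im W}$, and Lemma \ref{lem:Airy} has three consequences:
\begin{equation}\label{eq:Gt}
\begin{gathered}
G_t^{-1}\circ\nabla_t^\fid\circ G_t=d+2t\vp_0,\qquad G_t^{\pm1}\text{ is polynomially bounded on }\{|z|\leq r\},\\
G_t^{-1}U_t=1+O(t^{-1})\text{ in every }C^m\text{ norm on }\{r/2\leq|z|\leq r\}.
\end{gathered}
\end{equation}

\subsection{The $\ep$-connection of a large Higgs bundle}
For $b\in\MK$, let $e^{i\Im Z(b)/\ep}$ denote the character $c\mapsto\exp(i\Im Z_c(b)/\ep)$. It is trivial on small loops around $R$, so it acts on $\Theta_b$.

\begin{proposition}\label{prop:convert}
For small $\ep>0$, all $b\in\MK$ and all $\theta\in\Theta_b$,
\[
\dist\Big(\sC_\ep\big(\rho_t(b,\theta),X\big),\,H\big(b,\theta e^{i\Im Z(b)/\ep}\big)\Big)\leq C\ep.
\]
\end{proposition}

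\begin{proof}
On the Hermitian line bundle $\ML$, consider the flat unitary connection $\widehat D=D_\infty-2it\Im\lambda$. Its holonomy is $\vartheta=\theta e^{i\Im Z(b)/\ep}$. Let $(\widehat E,\widehat\vp)=H(b,\vartheta)$ be the Higgs bundle constructed from $(\ML,\widehat D)$. Away from the branch values, $\widehat E$ and $E$ are the same smooth bundle. By \eqref{eq:outside}, outside the discs we have
\begin{equation}\label{eq:hat}
\nabla^\app=\pi_*(\widehat D+2t\lambda)=\widehat D+2t\widehat\vp.
\end{equation}

On $U_p$, let $M$ and $M_j$, $j\geq3$, be the primitives of $\mu$ and $\lambda_j$ which vanish at $p$. The $\widehat D$-parallel unit sections are $e^{2it\Im(M+W)}v$ and $e^{2it\Im M_j}v_j$. Hence, in standard frames of $\widehat E$ and $E$, the identity map $\widehat E\to E$ over $U_p\setminus\{p\}$ is
\[
e^{2it\Im M}U_t\oplus\bigoplus_{j\geq3}e^{2it\Im M_j}.
\]
We replace $U_t$ in this expression by $G_tS$, where
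\[
S=1+(1-\chi)(G_t^{-1}U_t-1).
\]
This changes nothing for $|z|\geq3r/4$, and it gives a smooth isomorphism $\Gamma:\widehat E\to E$ over all of $X$. By \eqref{eq:Gt}, $\Gamma^{\pm1}$ is polynomially bounded, and $S=1+O(t^{-1})$ in every $C^m$ norm.

Let $\nabla=\nabla^\app+a$ be the flat connection of Proposition \ref{prop:exact}(i). Extend $S$ by the identity on the summands with $j\geq3$. By \eqref{eq:inside} and \eqref{eq:Gt}, on $U_p$ we have
\[
\Gamma^{-1}\circ\nabla\circ\Gamma=S^{-1}\circ(d+2t\widehat\vp)\circ S+O(e^{-\delta_2t})
\]
in $H^2$, for some $\delta_2>0$. The term $S^{-1}dS$ is $O(t^{-1})$. The term $2t(S^{-1}\widehat\vp S-\widehat\vp)$ is bounded and has type $(1,0)$.

Let $\pa_0$ be the $(1,0)$-connection on $\widehat E$ which interpolates, by means of $\chi$, between the trivial one in the standard frames on the discs and $\widehat D^{1,0}$ outside them. It is uniformly bounded. Combining the last formula with \eqref{eq:hat}, we obtain
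\[
\Gamma^{-1}\circ\nabla\circ\Gamma=(\dbar_{\widehat E}+\beta)+(\pa_0+2t\widehat\vp+\alpha),\qquad\|\beta\|_{H^2}\leq Ct^{-1},\quad\|\alpha\|_{H^2}\leq C,
\]
where $\beta$ has type $(0,1)$ and $\alpha$ has type $(1,0)$. Since $2t\ep=1$, the associated $\ep$-connection is
\[
(\dbar_{\widehat E}+\beta,\ \ep\pa_0+\widehat\vp+\ep\alpha).
\]
The Higgs bundles $H(b,\vartheta)$ form a compact family, so (M2) gives the estimate.
\end{proof}

\subsection{The Whitham limit}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $m_0$ comes from a large Higgs bundle whose spectral curve is near $b(0)$. On the part of $\MM^\circ$ over $X_0$, define
\[
T_\ep\big(H(b,\vartheta)\big)=\sC_\ep\Big(\rho_t\big(b,\vartheta e^{-i\Im Z(b)/\ep}\big),X_0\Big).
\]
This map is continuous by (M3). By Proposition \ref{prop:convert}, it moves the points of any compact set by at most $C\ep$.

By (M1), near each point of the fiber over $b(0)$, the part of $\MM$ over $X_0$ has coordinates $(x,\ep)$, with $x$ in a closed Euclidean ball $B_2$ of radius $2$. We choose the chart so small that the last assertion of Theorem \ref{thm:harmonic} applies to all spectral curves which occur in it. In these coordinates,
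\[
T_\ep(x,0)=(\tau_\ep(x),\ep),\qquad|\tau_\ep(x)-x|\leq C\ep.
\]
For $|y|\leq1$ and small $\ep$, the map $x\mapsto y+x-\tau_\ep(x)$ sends $B_2$ to itself. By Brouwer's theorem it has a fixed point, so $y$ is in the image of $\tau_\ep$.

Finitely many such charts cover the compact fiber. Hence, for suitable $\eta$ and $\ep_0$, we have $m_0=T_\ep(H(b_\ep(0),\vartheta_0))$ for some $b_\ep(0)$ near $b(0)$ and some $\vartheta_0$. Thus the monodromy of $m_0$ is
\[
\rho=\rho_t(b_\ep(0),\theta),\qquad\theta=\vartheta_0\,e^{-i\Im Z(b_\ep(0))/\ep}.
\]

Let $b_\ep(s)$ be the Whitham path over $X_s$ which starts at $b_\ep(0)$. By Theorem \ref{thm:harmonic}, we can write $\sH_t(\rho,X_s)=H(\tilde b_s,\tilde\theta_s)$, where $(\tilde b_s,\tilde\theta_s)$ is within $Ce^{-\delta t}$ of $(b_\ep(s),\theta)$. In particular, $\rho=\rho_t(\tilde b_s,\tilde\theta_s)$, and $\tilde b_s$ stays in a fixed compact subset of $\MB^\circ$. Since $m_s=\sC_\ep(\rho,X_s)$, Proposition \ref{prop:convert} gives
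\[
\dist\Big(m_s,\,H\big(\tilde b_s,\tilde\theta_s\,e^{i\Im Z(\tilde b_s)/\ep}\big)\Big)\leq C\ep.
\]
Replacing $(\tilde b_s,\tilde\theta_s)$ by $(b_\ep(s),\theta)$ moves this Higgs bundle by at most $C\ep^{-1}e^{-\delta/(2\ep)}$, which is $O(\ep)$.

Finally, the real periods are constant along $b_\ep$, so
\[
\theta\,e^{i\Im Z(b_\ep(s))/\ep}=\vartheta_0\exp\Big(\frac{Z(b_\ep(s))-Z(b_\ep(0))}{\ep}\Big)=\vartheta_s.
\]
This proves the theorem.
\end{proof}

\end{document}
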